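\documentclass[10pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage[bookmarks=true]{hyperref}

\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RH}{\mathbb{R}H}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\opA}{\mathbf{L}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\half}{\tfrac12}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

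\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Linear stability of all solvsolitons]{Linear stability of all expanding homogeneous Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solvsoliton other than the hyperbolic plane is strictly linearly stable under the curvature-normalized Ricci flow. Apart from this one exception, which is known to be only weakly stable, this is the full conjecture of Jablonski, Petersen, and Williams. It covers all expanding homogeneous Ricci solitons, including all homogeneous Einstein metrics of negative scalar curvature. If $\lambda$ is the soliton constant, the spectral gap is at least $|\lambda|/4$, with equality only for the product of two hyperbolic planes. We also determine the gap of every solvsoliton up to an error bounded by a universal multiple of $|\lambda|$. Dynamical stability under small square-integrable perturbations follows.
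\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Expanding homogeneous Ricci solitons are models for the long-time behavior of Ricci flow. For instance, immortal homogeneous solutions subconverge to them after rescaling \cite{BL18}. One would like to know whether these models also attract nearby solutions that have no symmetry at all, and the first step is to decide this for the linearized equation.

We use the framework of Guenther, Isenberg, and Knopf \cite{GIK}. A Ricci soliton, $\Rc = \lambda g + \half \mcl{L}_X g$, is a fixed point of the \emph{curvature-normalized Ricci flow}
\begin{equation}\label{eq:flow}
\partial_t g = -2\Rc + 2\lambda g + \mcl{L}_X g.
\end{equation}
In DeTurck gauge, the linearization at the fixed point is
\[ \partial_t h = \opA h := \Delta_L h + 2\lambda h + \mcl{L}_X h, \]
where $\Delta_L$ is the Lichnerowicz Laplacian. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and define the \emph{gap} of the soliton by
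\[ \gamma := \inf_{h \neq 0} \frac{-(\opA h,h)}{\|h\|^2}, \]
where $h$ runs over smooth, compactly supported symmetric 2-tensors. The soliton is \emph{strictly linearly stable} if $\gamma>0$, and \emph{weakly linearly stable} if $\gamma \geq 0$.

By a \emph{solvsoliton} we mean a simply connected solvable Lie group $\mcl{S}$ with a left-invariant metric such that
\[ \Ric = \lambda \id + D, \qquad \lambda<0, \]
for a derivation $D$ of the Lie algebra $\mfr{s}$. It is a \emph{nilsoliton} if $\mcl{S}$ is nilpotent. The Einstein case $D=0$ is included. B\"ohm and Lafuente proved that every expanding homogeneous Ricci soliton is isometric to a solvsoliton \cite[Corollary B]{BL23}. Lauret \cite{La11} put solvsolitons into a normal form up to isometry. We recall it in Theorem \ref{thm:lauret} and assume it throughout.

The stability of these metrics has so far been studied family by family. The solitons on $\mathrm{Nil}^3$, $\mathrm{Sol}^3$, and $\mathrm{Nil}^4$ were treated in \cite{GIK}. Jablonski, Petersen, and Williams \cite{JPW} derived pointwise curvature criteria from Koiso's Bochner formula \cite{Ko}. They verified them for all two-step nilsolitons, all nilsolitons of dimension at most six, and several families of solvable extensions. They also found solvsolitons on which the criteria fail, and observed that the hyperbolic plane $\RH^2$ is only weakly stable. In \cite{JPW2} they added many examples in dimensions seven and eight, proved stability after taking the product with a Gaussian soliton of large enough dimension, and conjectured that solvsolitons are always strictly linearly stable. The Einstein case is also recorded as an open question in \cite{GJ}. Symmetric spaces have been studied by other means \cite{Ba,Wu}. For gradient expanders, where a weighted norm is used, see \cite{De} and the recent work \cite{LT} on the K\"ahler case. In this paper we prove the conjecture of \cite{JPW2}, with $\RH^2$ as its only exception.

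We now describe the contents of the paper. In Section \ref{sec:criteria} we embed Koiso's formula in a one-parameter family of Bochner formulas adapted to a left-invariant frame. For an orthonormal basis $\{e_i\}$ of a metric Lie algebra, let $E_i := \ad_{e_i}$, and define symmetric endomorphisms $P,M,B$ and the mean curvature vector $H$ by
\begin{equation}\label{eq:PMB}
P := \sum_i E_i^*E_i, \quad M := \sum_i E_iE_i^*, \quad \ip{Be_i,e_j} := \tr(E_iE_j), \quad \ip{H,e_i} := \tr E_i.
\end{equation}
With $\Ro$ denoting the action of the curvature tensor on symmetric 2-tensors, one value of the parameter gives the following.

\begin{prop}\label{prop:bochner}
On any Lie group with a left-invariant metric, every smooth, compactly supported symmetric 2-tensor $h$ satisfies
\[ \|\nabla h\|^2 - 2(\Ro h,h) \geq \tfrac14 |H|^2 \|h\|^2 - \tfrac{9}{32}\big( (P + \half M - \tfrac13 B) \circ h, h \big). \]
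\end{prop}

The soliton equation prescribes a difference of the non-negative operators $M$ and $P$, whereas the error term above involves a sum. In Section \ref{sec:extensions} we use the Jacobi identity to bound the sum, independently of the dimension.

\begin{prop}\label{prop:structure}
Every solvsoliton satisfies $P + \half M \leq 2|\lambda| \id$ and $B \geq 0$.
\end{prop}

These two propositions compare $\gamma$ with
\[ \sigma := \tfrac14 |H|^2 + \half \tr D, \]
which is the gap of the scalar operator $\Delta + X$. In Section \ref{sec:abelian}, a second value of the parameter gives a sharp estimate when the nilradical is abelian. In Section \ref{sec:low-dim} we examine the few low-dimensional spaces that remain, and arrive at the main result.

\begin{thm}\label{thm:main}
Let $\mcl{S}$ be a solvsoliton of dimension $N$.
\begin{enumerate}
\item[(a)] If $\mcl{S}$ is not a hyperbolic plane, then it is strictly linearly stable, and
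\[ \gamma \geq \tfrac14 |\lambda|. \]
Equality holds if and only if $\mcl{S} = \RH^2 \times \RH^2$. The hyperbolic plane has $\gamma = 0$.
\item[(b)] In all cases,
\[ \sigma - \tfrac{9}{16}|\lambda| \leq \gamma \leq \sigma + 2|\lambda| \qquad \text{and} \qquad \sigma \geq \tfrac{N}{8}|\lambda|. \]
\item[(c)] If the nilradical is abelian, then $\gamma \geq \sigma - \frac14|\lambda|$, with equality whenever $\mcl{S}$ is the product of $\RH^2$ and a (possibly trivial) solvsoliton.
\end{enumerate}
\end{thm}

Part (a) contains all the examples of \cite{JPW,JPW2}, and shows that the Gaussian factor of \cite{JPW2} is needed for no solvsoliton except $\RH^2$. By (c), the product of $N/2$ hyperbolic planes, for which the criterion of \cite{JPW} gives only weak stability, has $\gamma = (\frac N8 - \frac14)|\lambda|$. Thus the growth rate in the bound $\gamma \geq (\frac N8 - \frac{9}{16})|\lambda|$ is optimal. We have not determined the best additive constant in the lower bound of (b); it lies between $\frac14$ and $\frac{9}{16}$.

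Williams and Wu \cite{WW} deduced dynamical stability from strict linear stability. For non-Einstein solitons their perturbations are supported in a fixed ball, and they asked for a decay condition that would suffice instead. In Section \ref{sec:dynamical} we show that square integrability does, using an energy argument in the manner of Schn\"urer, Schulze, and Simon \cite{SSS}.

\begin{thm}\label{thm:dynamical}
Let $(\mcl{S},g)$ be a solvsoliton other than a hyperbolic plane, and let $X$ generate the automorphisms with differential $e^{tD}$. Fix $0<\rho<1$ and $0<\gamma'<\gamma$, and set $\|h\|_* := \|h\|_{C^{2,\rho}} + \|h\|$. There are $\delta, C>0$ with the following property. If $h_0$ is smooth and $\|h_0\|_* \leq \delta$, then \eqref{eq:flow}, in DeTurck gauge relative to $g$, has a solution $g + h(t)$ for all $t \geq 0$ with $h(0) = h_0$, and
\[ \|h(t)\|_* \leq C e^{-\gamma' t} \|h_0\|_*. \]
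\end{thm}

\section{Criteria for linear stability}\label{sec:criteria}

The aim of this section is to write the quadratic form of $\opA$ as a sum of squares minus an algebraic error, and then to estimate the error. We use the curvature conventions of \cite{JPW}, so $(\Ro h)_{ij} = R_{ipqj}h^{pq}$ and $\Ro g = \Rc$. Set
\[ q(h) := \|\nabla h\|^2 - 2(\Ro h,h). \]
We take two facts from \cite[Section 2]{JPW}. First, on a solvsoliton, integration by parts gives
\begin{equation}\label{eq:form}
-(\opA h,h) = q(h) + \half (\tr D) \|h\|^2 .
\end{equation}
Since $\tr D = \scal - N\lambda$, the gap depends only on $\lambda$ and the isometry class of the metric. Second, in the Einstein case, Koiso's formula gives
\begin{equation}\label{eq:koiso}
-(\opA h,h) \geq -\lambda \|h\|^2 - (\Ro h,h).
\end{equation}

The rest of this section applies to any Lie group with a left-invariant metric.

\subsection{Curvature}

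Regard $\{e_i\}$ as a left-invariant frame, and write
\[ c_{ijk} := \ip{[e_i,e_j],e_k}, \qquad \Gamma_{ijk} := \ip{\nabla_{e_i} e_j,e_k} = \half (c_{ijk} - c_{jki} + c_{kij}). \]
Let $\Gamma_i$ be the skew endomorphism $e_j \mapsto \nabla_{e_i} e_j$. A symmetric 2-tensor $h$ is a function with values in symmetric matrices, and $\nabla_{e_i} h = e_i(h) + [\Gamma_i,h]$. Norms of tensors are sums over all ordered sets of indices.

We attach to $h$ a vector $\eta$ and three 3-tensors, each skew in its first two indices:
\begin{align*}
\eta_k &:= \tr(E_k h), &
U_{ijk} &:= \sum_m (h_{im}c_{mjk} + h_{jm}c_{imk}), \\
Y_{ijk} &:= \sum_m c_{ijm}h_{mk}, &
W_{ijk} &:= \sum_m (h_{jm}c_{mki} + h_{im}c_{kmj}).
\end{align*}
For any 3-tensor $K$ with this symmetry, let
\[ \widehat K_{ijk} := K_{ijk} - \tfrac13 (K_{ijk} + K_{jki} + K_{kij}). \]

Pointwise calculations will be reduced to calculations in $\R^3$. Choose the basis so that, at the point in question, $h$ is diagonal with eigenvalues $h_i$. For each ordered triple $(i,j,k)$, repetitions allowed, put
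\[ x := (c_{jki},\, c_{kij},\, c_{ijk}), \qquad t := (h_i,\, h_j,\, h_k). \]
In the same way, a tensor $K$ determines the vector $(K_{jki},K_{kij},K_{ijk})$. The vectors $u,y,w$ determined by $U,Y,W$ are given by
\[ u_3 = x_3(t_1+t_2), \qquad y_3 = x_3t_3, \qquad w_3 = x_1t_2 + x_2t_1, \]
and cyclic permutations. Passing from $K$ to $\widehat K$ corresponds to orthogonal projection onto $(1,1,1)^\perp$, which we also denote by a hat. Inner products are recovered by summation; for example, $\half \ip{U,W} = \frac16 \sum_{ijk} \ip{u,w}$. Comparing coefficients of $x_1x_2$ shows that $\ip{u-y,w} = 2\sum_{\mathrm{cyc}} x_1x_2t_3^2$. Hence
\begin{equation}\label{eq:sums}
\frac16 \sum_{ijk} \ip{u-y,w} = -\tr(Bh^2), \qquad
\frac16 \sum_{ijk} |x|^2|t|^2 = \tr\big( (P+\half M) h^2 \big).
\end{equation}

\begin{lem}\label{lem:Z}
The quadratic form $Z(h) := \sum_i |[\Gamma_i,h]|^2 - 2\ip{\Ro h,h}$ satisfies
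\[ Z(h) = \half |U-Y|^2 - \half \ip{U-Y,W} + 2|\eta|^2. \]
\end{lem}

\begin{proof}
The sectional curvatures are
\[ R_{ijji} = \sum_k \big( -\Gamma_{iik}\Gamma_{jjk} + \Gamma_{ijk}\Gamma_{jik} + c_{ijk}\Gamma_{kij} \big), \]
and $\sum_i h_i\Gamma_{iik} = \sum_i h_i c_{kii} = \eta_k$. Let $\xi := (\Gamma_{ijk},\Gamma_{jki},\Gamma_{kij})$, so that $\xi_3 = \half(x_1+x_2-x_3)$ and cyclically. Since $\ip{\Ro h,h} = \sum_{ij} R_{ijji}h_ih_j$,
\[ Z(h) - 2|\eta|^2 = \frac16 \sum_{ijk} \sum_{\mathrm{cyc}} \Big( 2\xi_3^2 (t_1-t_2)^2 - 4t_1t_2 (x_3\xi_3 - \xi_1\xi_2) \Big). \]
In the cyclic sum, the coefficient of $t_3^2$ is $2(\xi_1^2+\xi_2^2) = |x|^2 - 2x_1x_2$. The coefficient of $t_1t_2$ is $-4\xi_3(\xi_3+x_3) + 4\xi_1\xi_2 = 2(x_3^2 - x_1^2 - x_2^2)$. The cyclic sum therefore equals
\[ \sum_{\mathrm{cyc}} \big( x_3^2(t_1+t_2-t_3)^2 - 2x_1x_2t_3^2 \big) = |u-y|^2 - \ip{u-y,w}. \qedhere \]
\end{proof}

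\subsection{A family of Bochner formulas}

The field $e_i$ has divergence $-\tr E_i$, so the operators
\[ p_i := e_i - \half \tr E_i \]
are skew-symmetric on compactly supported functions. As $\tr \ad$ vanishes on commutators, $[p_i,p_j] = \sum_k c_{ijk}p_k$. Define
\[ F_{ijk} := p_ih_{jk} - p_jh_{ik}, \qquad v_k := \sum_i p_ih_{ik}. \]

\begin{prop}\label{prop:family}
For $\epsilon \in \R$, let $K := (1-\epsilon)U - (1+\epsilon)Y - \half W$ and
\[ \ell_\epsilon(h) := \half |\widehat K|^2 + (\tfrac32 - \epsilon)^2 |\eta|^2 - Z(h). \]
Then, for compactly supported $h$,
\[ q(h) = \tfrac14|H|^2\|h\|^2 + \half \|F + \widehat K\|^2 + \|v + (\tfrac32-\epsilon)\eta\|^2 - \int \ell_\epsilon(h). \]
\end{prop}

\begin{proof}
The numbers $\omega_{ijk} := \sum_m (p_ih_{km},h_{jm})$ are skew in $j,k$. Set
\[ \mcl{E} := \sum_{ijk} c_{ijk}\,\omega_{ijk} = \sum_{ijk} c_{kij}\,\omega_{ijk}, \qquad \mcl{J} := \sum_{ijk} c_{jki}\,\omega_{ijk}. \]
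The operator $\nabla_{e_i}$ is the sum of the constant $\half \tr E_i$ and the skew-symmetric operator $p_i + [\Gamma_i,\cdot\,]$. Also,
\[ 2\sum_i (p_ih,[\Gamma_i,h]) = 4\sum_{ijk} \Gamma_{ijk}\,\omega_{ijk} = 4\mcl{E} - 2\mcl{J}. \]
It follows that
\[ q(h) = \tfrac14|H|^2\|h\|^2 + \sum_i \|p_ih\|^2 + 4\mcl{E} - 2\mcl{J} + \int Z(h). \]
By the commutation relations,
\begin{align*}
\mcl{J} = \sum_{jkm} ([p_j,p_k]h_{km},h_{jm})
&= \sum_{jkm} (p_jh_{km},p_kh_{jm}) - \|v\|^2 \\
&= \sum_i \|p_ih\|^2 - \half\|F\|^2 - \|v\|^2,
\end{align*}
and so
\begin{equation}\label{eq:q-middle}
q(h) = \tfrac14|H|^2\|h\|^2 + \half\|F\|^2 + \|v\|^2 + 4\mcl{E} - \mcl{J} + \int Z(h).
\end{equation}

It remains to complete the squares. We have $\half(F,K) = \sum (p_ih_{jk},K_{ijk})$ for any $K$ that is skew in $i,j$, and
\[ \sum_{ijkm} c_{mjk}(p_ih_{jk},h_{im}) = \sum_{im} (p_i\eta_m,h_{im}) = -(v,\eta). \]
The definitions of $U,Y,W$ now give
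\[ \half(F,U) = \mcl{E} - (v,\eta), \qquad \half(F,Y) = -\mcl{E}, \qquad \half(F,W) = \mcl{J} + (v,\eta). \]
The cyclic sum of $F$ vanishes, so
\[ (F,\widehat K) = (F,K) = 4\mcl{E} - \mcl{J} - (3-2\epsilon)(v,\eta). \]
Substituting this into \eqref{eq:q-middle} proves the formula.
\end{proof}

\begin{rem}
On a unimodular group, the case $\epsilon = \half$ is Koiso's formula. The tensor $F + U - Y$ is the Lie algebra differential of $h$, viewed as a 1-cochain for the representation $p \otimes \ad$. In this respect the formulas resemble those of Matsushima and Murakami \cite{MM}. We will use $\epsilon = 0$ and $\epsilon = \frac18$.
\end{rem}

\subsection{Estimates}

We begin with $\epsilon = 0$. Since $|\widehat K| \leq |K|$, Lemma \ref{lem:Z} gives $\ell_0(h) \leq \frac18|W|^2 + \frac14|\eta|^2$. Using $W_{ijk} = (E_kh)_{ji} - (E_kh)_{ij}$ and \eqref{eq:form}, we obtain a first criterion.

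\begin{cor}\label{cor:Lambda}
Define
\[ \Lambda(h) := \tr(Ph^2) + \sum_k \Big( \big(\tr (E_kh)\big)^2 - \tr\big((E_kh)^2\big) \Big). \]
If a solvsoliton satisfies $\Lambda(h) \leq C|h|^2$ for all symmetric $h$, then $\gamma \geq \sigma - \frac14 C$.
\end{cor}

The advantage of $\epsilon = \frac18$ is that $(\frac{11}{8})^2 < 2$, so the terms involving $\eta$ can be discarded.

\begin{proof}[Proof of Proposition \ref{prop:bochner}]
By Lemma \ref{lem:Z},
\[ \ell_{1/8}(h) \leq \frac16 \sum_{ijk} \Big( \tfrac{1}{64} |7\hat u - 9\hat y - 4\hat w|^2 - |u-y|^2 + \ip{u-y,w} \Big). \]
We claim that, for all $x,t \in \R^3$,
\begin{equation}\label{eq:six}
\tfrac{1}{64} |7\hat u - 9\hat y - 4\hat w|^2 - |u-y|^2 + \ip{u-y,w} \leq \tfrac{9}{32}|x|^2|t|^2 + \tfrac{3}{32}\ip{u-y,w}.
\end{equation}
Given this, \eqref{eq:sums} yields $\ell_{1/8}(h) \leq \frac{9}{32}\tr\big((P + \half M - \frac13 B)h^2\big)$, and Proposition \ref{prop:family} finishes the proof.

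To prove the claim, let $s := \sum u_a = \sum w_a$ and $s' := \sum y_a$. We need two identities:
\[ |x|^2|t|^2 = 2|y|^2 + |w|^2 - s'^2, \qquad \ip{u+y,\,u-y+w} = s^2 - s'^2. \]
The first is a direct expansion. The second follows from $u+y = (\sum t_a)\,x$ and $\ip{x,u-y+w} = (\sum x_a)(s-s')$. Thus $64$ times the right side of \eqref{eq:six} minus $64$ times the left side equals
\begin{multline*}
18\big(2|y|^2 + |w|^2 - s'^2\big) - 58\ip{u-y,w} + 64|u-y|^2 - |7\hat u - 9\hat y - 4\hat w|^2 \\
+ 8\big( \ip{u+y,\,u-y+w} - s^2 + s'^2 \big),
\end{multline*}
where the second line is zero. Split each vector into its components orthogonal and parallel to $(1,1,1)$, so that, for example, $\ip{u,y} = \ip{\hat u,\hat y} + \frac13 ss'$. The expression becomes
\begin{align*}
&23|\hat u|^2 + 11|\hat y|^2 + 2|\hat w|^2 - 2\ip{\hat u,\hat y} + 6\ip{\hat u - \hat y,\hat w} + \tfrac13(16s^2 - 62ss' + 62s'^2) \\
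&\quad = \half|3\hat u - 3\hat y + 2\hat w|^2 + \tfrac72|\hat u + \hat y|^2 + 15|\hat u|^2 + 3|\hat y|^2 + \tfrac{31}{6}(s-2s')^2 + \tfrac16 s^2,
\end{align*}
which is non-negative.
\end{proof}

\section{Nilsolitons and their extensions}\label{sec:extensions}

In this section we prove Proposition \ref{prop:structure} and Theorem \ref{thm:main}(b). The quantities $\gamma$, $\sigma$, $\lambda$, $P$, and $M$ all scale in the same way, so \emph{from now on we take $\lambda = -1$}.

\subsection{Structure}

We rely on the following results of Heber and Lauret.

\begin{thm}[\cite{He,La01,La11}]\label{thm:lauret}
Up to isometry, the solvsolitons with $\lambda=-1$ are the orthogonal semi-direct products $\mfr{s} = \mfr{n} \rtimes \mfr{a}$ in which
\begin{enumerate}
\item[(a)] $\mfr{n}$ is a nilsoliton, possibly abelian, with $\Ric_{\mfr{n}} = -\id + D_{\mfr{n}}$;
\item[(b)] $\mfr{a}$ is a space of commuting symmetric derivations of $\mfr{n}$, with inner product $\ip{A,A'} = \tr(AA')$.
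\end{enumerate}
The derivation $D_{\mfr{n}}$ is positive definite, and $D|_{\mfr{a}} = 0$, $D|_{\mfr{n}} = D_{\mfr{n}} - H$. A given Lie group has at most one solvsoliton metric up to isometry and scaling.
\end{thm}

Here $\mfr{n}$ is the nilradical, and $H \in \mfr{a}$ is regarded as a derivation of $\mfr{n}$. We write
\[ n := \dim \mfr{n}, \qquad r := \dim \mfr{a}, \qquad \tau := \tr D_{\mfr{n}}. \]
Let $P_{\mfr{n}}$ and $M_{\mfr{n}}$ be the operators \eqref{eq:PMB} of $\mfr{n}$. By the usual formula for the Ricci curvature of a nilpotent group \cite[7.38]{Be}, the nilsoliton equation reads
\begin{equation}\label{eq:nilsoliton}
\tfrac14 M_{\mfr{n}} - \half P_{\mfr{n}} = D_{\mfr{n}} - \id.
\end{equation}

The eigenspaces of a symmetric derivation form an orthogonal grading of $\mfr{n}$, so such a derivation commutes with $P_{\mfr{n}}$ and $M_{\mfr{n}}$. Together with \eqref{eq:nilsoliton}, this shows that $D_{\mfr{n}}$, $P_{\mfr{n}}$, $M_{\mfr{n}}$, and the elements of $\mfr{a}$ all commute. Fix an orthonormal basis $e_1,\dots,e_n$ of $\mfr{n}$ with
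\[ D_{\mfr{n}}e_i = d_ie_i, \qquad P_{\mfr{n}}e_i = P_ie_i, \qquad M_{\mfr{n}}e_i = M_ie_i, \qquad Ae_i = \ip{\alpha_i,A}e_i, \]
where $\alpha_i \in \mfr{a}$. If $c_{ijk} \neq 0$, then $d_k = d_i+d_j$ and $\alpha_k = \alpha_i+\alpha_j$. In particular $c_{ijj} = 0$, because $d_i>0$. The map $A \mapsto (\ip{\alpha_i,A})_i$ embeds $\mfr{a}$ isometrically in $\R^n$. Hence $r \leq n$, and
\begin{equation}\label{eq:frame}
\sum_i \ip{\alpha_i,A}^2 = |A|^2, \qquad \sum_i |\alpha_i|^2 = r, \qquad \Big|\sum_i t_i\alpha_i\Big|^2 \leq \sum_i t_i^2
\end{equation}
for all $(t_i) \in \R^n$, with equality only on the image of $\mfr{a}$. Also $H = \sum_i \alpha_i$.

We will use the moment map description of $\Ric_{\mfr{n}}$, as in \cite{La11}. Identify $\mfr{n} \otimes \mfr{n}$ with $n \times n$ matrices, on which $\mfr{gl}(\mfr{n})$ acts by $E \cdot J := EJ + JE^*$. View the bracket as the map $\mu(J) := \sum_{ab} J_{ab}[e_a,e_b]$, and let $(\pi(E)\mu)(J) := E\mu(J) - \mu(E \cdot J)$. Both actions are representations that respect adjoints, and $\pi(E)\mu = 0$ exactly when $E$ is a derivation. Moreover,
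\begin{equation}\label{eq:moment}
\ip{\pi(E)\mu,\mu} = \tr\big(E(M_{\mfr{n}} - 2P_{\mfr{n}})\big) = 4\tr\big(E(D_{\mfr{n}} - \id)\big).
\end{equation}
Taking $E = D_{\mfr{n}}$ and $E = H$ gives $\tr D_{\mfr{n}}^2 = \tau$ and $\tr(HD_{\mfr{n}}) = \tr H = |H|^2$. Therefore $\tr D = \tau - |H|^2 = \tr D^2$, and
\begin{equation}\label{eq:sigma-tau}
\sigma = \half\tau - \tfrac14|H|^2 \geq \tfrac14\tau,
\end{equation}
with equality if and only if the metric is Einstein.

\subsection{Estimates for the structure constants}

\begin{prop}\label{prop:theta}
For each $i$, we have $P_i + \half M_i + 2|\alpha_i|^2 \leq 2$.
\end{prop}

The idea is to measure how far the cobracket $\mu^*$ is from being a 1-cocycle. The cocycle condition is the compatibility axiom for Drinfeld's Lie bialgebras \cite{Dr}. It need not hold here, but the norm of the defect can be computed exactly.

\begin{proof}
We may take $i=1$. Put $\theta := P_1 + \half M_1$. In this proof, indices run from $1$ to $n$ and $E_z$ is the adjoint map of $e_z$ on $\mfr{n}$. Let $J_z := \mu^*e_z$, which is the skew matrix $(c_{abz})_{ab}$, and note that $\mu\mu^* = M_{\mfr{n}}$. Define skew matrices
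\[ \Phi_z := E_z \cdot J_1 + \big( \mu^*[e_1,e_z] - E_1 \cdot J_z \big). \]
We compute $\sum_z |\Phi_z|^2$ in four parts.

First, $E_z$ is a derivation, so $E_z^* \cdot J_1 = \mu^*(E_z^*e_1)$. This gives $\sum_z |E_z^* \cdot J_1|^2 = \sum_{ab} M_a c_{ab1}^2$. Also,
\[ \sum_z \big( |E_z \cdot J_1|^2 - |E_z^* \cdot J_1|^2 \big) = \ip{(P_{\mfr{n}} - M_{\mfr{n}}) \cdot J_1,J_1} = 2\sum_{ab} (P_a - M_a)c_{ab1}^2. \]
Add these, and use \eqref{eq:nilsoliton} and the fact that $d_a + d_b = d_1$ when $c_{ab1} \neq 0$:
\begin{equation}\label{eq:part1}
\sum_z |E_z \cdot J_1|^2 = 4\sum_{ab} (1-d_a)c_{ab1}^2 = (4-2d_1)M_1.
\end{equation}

Second, the map $e_z \mapsto \mu^*[e_1,e_z] - E_1 \cdot J_z$ is the adjoint of $\pi(E_1^*)\mu$. We have $\pi(E_1)\mu = 0$ and $[D_{\mfr{n}},E_1] = d_1E_1$, so by \eqref{eq:moment},
\begin{equation}\label{eq:part2}
\begin{aligned}
\sum_z |\mu^*[e_1,e_z] - E_1 \cdot J_z|^2 &= \ip{\pi([E_1,E_1^*])\mu,\mu} \\
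&= 4\tr\big([D_{\mfr{n}},E_1]E_1^*\big) = 4d_1P_1.
\end{aligned}
\end{equation}

Third, $\mu(E_z \cdot J_1) = E_zM_{\mfr{n}}e_1 = -M_1[e_1,e_z]$, so
\begin{equation}\label{eq:part3}
\sum_z \ip{E_z \cdot J_1,\mu^*[e_1,e_z]} = -M_1P_1.
\end{equation}

Fourth, summing over all indices,
\[ \sum_z \ip{E_z \cdot J_1,E_1 \cdot J_z} = 2\sum c_{zma}c_{mb1}\big( c_{1la}c_{lbz} - c_{1lb}c_{laz} \big). \]
The second term vanishes, since $\sum_{za} c_{zma}c_{laz} = -\tr(E_mE_l)$ and the Killing form of $\mfr{n}$ is zero. In the first term we antisymmetrize in $m,b$ and apply the Jacobi identity:
\begin{equation}\label{eq:part4}
\begin{aligned}
\sum_z \ip{E_z \cdot J_1,E_1 \cdot J_z}
&= 2\sum_{lmb} c_{mb1}\ip{[[e_l,e_b],e_m],[e_1,e_l]} \\
&= \sum_{lmb} c_{mb1}\ip{[e_l,[e_b,e_m]],[e_1,e_l]} = M_1P_1.
\end{aligned}
\end{equation}
The last step uses $\sum_{mb} c_{mb1}[e_b,e_m] = -M_1e_1$.

Combine \eqref{eq:part1}--\eqref{eq:part4} and substitute $d_1 = 1 + \frac14M_1 - \half P_1$. The result is
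\begin{equation}\label{eq:Phi}
\sum_z |\Phi_z|^2 = (4-2d_1)M_1 + 4d_1P_1 - 4M_1P_1 = 2\theta(2-\theta).
\end{equation}
Thus $\theta \leq 2$, which settles the case $\alpha_1 = 0$. The case $\theta = 0$ follows from \eqref{eq:frame}.

For the remaining case we look at one entry of each $\Phi_z$. Since $c_{abb} = 0$,
\[ (\Phi_z)_{1z} = \sum_m \big( -c_{zm1}^2 + c_{1zm}^2 - c_{1mz}^2 \big), \]
and this is zero for $z=1$. The weights add under brackets, so
\[ \sum_{z \neq 1} (\Phi_z)_{1z}\,\alpha_z = -\half M_1\alpha_1 - P_1\alpha_1 = -\theta\alpha_1. \]
Take the inner product with $\alpha_1$. Using the Cauchy--Schwarz inequality, the bound $2(\Phi_z)_{1z}^2 \leq |\Phi_z|^2$, \eqref{eq:Phi}, and \eqref{eq:frame}, we get
\[ \theta^2|\alpha_1|^4 \leq \theta(2-\theta)\sum_{z \neq 1} \ip{\alpha_z,\alpha_1}^2 = \theta(2-\theta)\,|\alpha_1|^2\big(1-|\alpha_1|^2\big). \]
After division by $\theta|\alpha_1|^2$, this is $\theta + 2|\alpha_1|^2 \leq 2$.
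\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
The Killing form of $\mfr{s}$ has $\mfr{n}$ in its kernel and agrees with the inner product on $\mfr{a}$. So $B$ is the orthogonal projection onto $\mfr{a}$. For $A \in \mfr{a}$ we have $\ip{PA,e_i} = \sum_j \ip{\alpha_j,A}c_{ijj} = 0$, and therefore
\[ PA = A, \qquad MA = 0, \qquad Pe_i = (P_i + |\alpha_i|^2)e_i, \qquad Me_i = (M_i + 2|\alpha_i|^2)e_i. \]
Now apply Proposition \ref{prop:theta}.
\end{proof}

\begin{cor}\label{cor:tau}
Every solvsoliton satisfies $\tau \geq \frac13(2n+r) \geq \half N$.
\end{cor}

\begin{proof}
The operators $P_{\mfr{n}}$ and $M_{\mfr{n}}$ have the same trace, which equals $4(n-\tau)$ by \eqref{eq:nilsoliton}. Summing Proposition \ref{prop:theta} over $i$ gives $6(n-\tau) + 2r \leq 2n$. The second inequality holds because $r \leq n$.
\end{proof}

\subsection{The size of the gap}

Upper bounds for $\gamma$ require test functions. The next lemma is a case of a known result on amenable groups \cite{Po}, and we include the short proof.

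\begin{lem}\label{lem:scalar}
On a solvsoliton, the infimum of $\|df\|^2/\|f\|^2$ over non-zero $f \in C_c^\infty(\mcl{S})$ is $\frac14|H|^2$.
\end{lem}

\begin{proof}
The lower bound follows from $\|df\|^2 = \sum_i \|p_if\|^2 + \frac14|H|^2\|f\|^2$. Write points of $\mcl{S}$ as $\nu\exp A$, with $A \in \mfr{a}$ and $\nu$ in the nilradical $\mcl{N}$. The two factors are orthogonal, and the volume form is $e^{-\tr A}\,d\nu\,dA$. For $f = e^{\tr A/2}\chi(A)\psi(\nu)$,
\[ \frac{\|df\|^2}{\|f\|^2} \leq \frac14|H|^2 + \frac{\int_{\mfr{a}} |d\chi|^2}{\int_{\mfr{a}} \chi^2} + C_\chi \frac{\int_{\mcl{N}} |d\psi|^2}{\int_{\mcl{N}} \psi^2}, \]
where $C_\chi$ depends only on the support of $\chi$. We first make the middle term small by dilating $\chi$. Since $D_{\mfr{n}}>0$, we can then make the last term small by composing $\psi$ with the automorphism $e^{-sD_{\mfr{n}}}$ for large $s$.
\end{proof}

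\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Propositions \ref{prop:bochner} and \ref{prop:structure}, with \eqref{eq:form}, give $\gamma \geq \sigma - \frac{9}{16}$. Corollary \ref{cor:tau} and \eqref{eq:sigma-tau} give $\sigma \geq N/8$. Finally, for $h = fg$,
\[ \frac{-(\opA h,h)}{\|h\|^2} = \frac{\|df\|^2}{\|f\|^2} - \frac{2\scal}{N} + \half\tr D. \]
Since $\scal = \tr D - N \geq -N$, Lemma \ref{lem:scalar} shows that $\gamma \leq \sigma + 2$.
\end{proof}

\section{Two-step solvsolitons}\label{sec:abelian}

Here we prove Theorem \ref{thm:main}(c). The lower bound comes from Corollary \ref{cor:Lambda}, and equality comes from holomorphic quadratic differentials on $\RH^2$.

\subsection{Estimates}

For the moment let $\mfr{n}$ be any nilsoliton. Given $h$, write $a$ for its restriction to $\mfr{a} \times \mfr{a}$, write $b_i \in \mfr{a}$ for the $\mfr{a}$-component of $he_i$, and let $h_{ij} := \ip{he_i,e_j}$ for $1 \leq i,j \leq n$. Then
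\[ |h|^2 = |a|^2 + 2\sum_i |b_i|^2 + \sum_i h_{ii}^2 + 2\sum_{i<j} h_{ij}^2. \]
The formula for $P$ in the proof of Proposition \ref{prop:structure} gives
\[ \tr(Ph^2) = |a|^2 + \sum_i |b_i|^2 + \sum_i (P_i + |\alpha_i|^2)|he_i|^2. \]
An orthonormal basis of $\mfr{a}$ contributes $|\sum_i h_{ii}\alpha_i|^2 - \sum_{ij} \ip{\alpha_i,\alpha_j}h_{ij}^2$ to the sum defining $\Lambda$. Hence, with $E_i$ again acting on all of $\mfr{s}$,
\begin{equation}\label{eq:blocks}
\Lambda(h) = \Lambda_0(h) + \sum_{i=1}^n \Big( P_i|he_i|^2 + \big(\tr(E_ih)\big)^2 - \tr\big((E_ih)^2\big) \Big),
\end{equation}
where
\[ \Lambda_0(h) := |a|^2 + \sum_i (1+|\alpha_i|^2)|b_i|^2 + \Big|\sum_i h_{ii}\alpha_i\Big|^2 + \sum_{i<j} |\alpha_i-\alpha_j|^2h_{ij}^2. \]
By \eqref{eq:frame} we have $|\alpha_i|^2 \leq 1$, $|\alpha_i-\alpha_j|^2 \leq 2$, and $|\sum h_{ii}\alpha_i|^2 \leq \sum h_{ii}^2$. Comparing term by term,
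\begin{equation}\label{eq:Lambda0}
\Lambda_0(h) \leq |h|^2.
\end{equation}

\begin{prop}\label{prop:abelian}
If $\mfr{n}$ is abelian, then $\gamma \geq \sigma - \frac14 \geq \frac14(n-1)$. The second inequality is strict unless the metric is Einstein.
\end{prop}

\begin{proof}
In this case $P_i = 0$, and $E_ih$ has rank at most one because its image lies in $\R e_i$. So $\Lambda = \Lambda_0$, and Corollary \ref{cor:Lambda} applies with $C=1$. The rest follows from \eqref{eq:sigma-tau}, as $\tau = n$.
\end{proof}

\subsection{Products with the hyperbolic plane}

\begin{prop}\label{prop:product}
Let $\mcl{S} = \RH^2 \times \mcl{S}'$, where $\mcl{S}'$ is a point or any solvsoliton with $\lambda = -1$. Then $\gamma \leq \sigma - \frac14$.
\end{prop}

\begin{proof}
In the disc model, let $k := \mathrm{Re}(dz^2)$. Its norm is a constant multiple of $(1-|z|^2)^2$, so $k \in L^2$. It is trace-free, so $\Ro k = k$. It is also a divergence-free Codazzi tensor, so the Weitzenb\"ock formula gives $\nabla^*\nabla k = \Ro k - k \circ \Ric = 2\Ro k$. The equation $\nabla^*\nabla k = 2\Ro k$ persists for the pull-back of $k$ to $\mcl{S}$. Consequently $q(fk) = \int |df|^2|k|^2$ for all $f \in C_c^\infty(\mcl{S})$.

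Take $f = \chi f'$, where $\chi$ runs through an exhausting sequence of cutoff functions on $\RH^2$ with bounded gradients, and $f' \in C_c^\infty(\mcl{S}')$. Lemma \ref{lem:scalar}, applied to $\mcl{S}'$, and \eqref{eq:form} give $\gamma \leq \frac14|H'|^2 + \half\tr D$. Since $|H|^2 = 1 + |H'|^2$, this is the claim.
\end{proof}

Propositions \ref{prop:abelian} and \ref{prop:product} prove Theorem \ref{thm:main}(c). In particular, the product of $m$ hyperbolic planes has $\gamma = \frac14(m-1)$.

\section{Low-dimensional examples}\label{sec:low-dim}

The estimates obtained so far give $\gamma > \frac14$ as soon as $n \geq 4$. In this section we treat the smaller nilradicals and complete the proof of the main theorem.

\subsection{Two symmetric spaces}

\begin{lem}\label{lem:symmetric}
The spaces $\RH^3$ and $\SL(3,\R)/\SO(3)$ have $\gamma \geq \frac13$.
\end{lem}

\begin{proof}
In both cases the isotropy algebra is $\mfr{so}(3)$. The tangent space is its irreducible representation of dimension $2j+1$, with $j=1$ and $j=2$ respectively. On a symmetric space with simple isotropy algebra, the curvature term in the Lichnerowicz Laplacian is a fixed multiple of the Casimir operator, which acts by $l(l+1)$ on the representation of dimension $2l+1$. This curvature term is $\Ric = -\id$ on vectors, and it is $-2\Ro - 2\id$ on symmetric 2-tensors, where $l \leq 2j$. Hence
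\[ \Ro \leq -1 + \frac{2j(2j+1)}{2j(j+1)} = \frac{j}{j+1} \leq \frac23, \]
and we conclude with \eqref{eq:koiso}.
\end{proof}

\subsection{Extensions of the Heisenberg algebra}

\begin{prop}\label{prop:heisenberg}
If $\mfr{n}$ is the three-dimensional Heisenberg algebra, then $\gamma > \frac14$.
\end{prop}

\begin{proof}
We may order the basis so that $[e_1,e_2] = ce_3$. Then $c^2 = \frac23$, $D_{\mfr{n}} = \frac23\diag(1,1,2)$, $P_{\mfr{n}} = \frac23\diag(1,1,0)$, and $\tau = \frac83$. Since $\alpha_3 = \alpha_1+\alpha_2$, we have $r \leq 2$ and $H = 2\alpha_3$. If $r=2$, then $\mfr{s}$ is the Iwasawa subalgebra of $\mfr{sl}(3,\R)$. By uniqueness the metric is the symmetric one, and Lemma \ref{lem:symmetric} applies. So assume $r \leq 1$.

For $i=1,2$, the image of $E_ih$ lies in the span of $e_i$ and $e_3$. Thus $(\tr(E_ih))^2 - \tr((E_ih)^2)$ is twice the determinant of $E_ih$ on that plane. For $i=3$ this quantity vanishes. By \eqref{eq:blocks},
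\begin{align*}
\Lambda(h) - \Lambda_0(h) &= \tfrac23\big(|he_1|^2 + |he_2|^2\big) \\
&\quad + 2c\big( \ip{\alpha_1-\alpha_2,b_3}h_{12} - \ip{\alpha_1,b_1}h_{23} + \ip{\alpha_2,b_2}h_{13} \big).
\end{align*}
Let $\zeta := |\alpha_1-\alpha_2|^2$. Proposition \ref{prop:theta} gives $|\alpha_1|^2, |\alpha_2|^2 \leq \frac23$, so the second line is at most
\[ \zeta h_{12}^2 + \tfrac23\big( |b_1|^2 + |b_2|^2 + |b_3|^2 + h_{13}^2 + h_{23}^2 \big). \]
With \eqref{eq:Lambda0}, this yields
\begin{equation}\label{eq:heis}
\Lambda(h) \leq \Lambda_0(h) + \tfrac23\big(|h|^2 - |a|^2 - h_{33}^2\big) + \half\zeta|h|^2 \leq \big(\tfrac53 + \half\zeta\big)|h|^2.
\end{equation}

If $r=0$, then $\sigma = \frac43$ and $\zeta = 0$, and Corollary \ref{cor:Lambda} gives $\gamma \geq \frac{11}{12}$. If $r=1$, then $1 = \sum|\alpha_i|^2 = \frac32|\alpha_3|^2 + \half\zeta$. Hence $\sigma = \frac43 - |\alpha_3|^2 = \frac23 + \frac13\zeta$, and
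\[ \gamma \geq \tfrac14 + \tfrac{5}{24}\zeta. \]
This leaves the case $r=1$, $\zeta = 0$, in which the weights are $(1,1,2)/\sqrt6$ times a unit vector. Suppose that $\Lambda(h) = \frac53|h|^2$. Then \eqref{eq:heis} forces $a=0$, $h_{33}=0$, and equality in \eqref{eq:Lambda0}. The last condition means that the $b_i$ vanish and that $(h_{ij})$ is a multiple of $\diag(1,1,2)$. So $h=0$. Corollary \ref{cor:Lambda} therefore applies with some $C<\frac53$, and again $\gamma>\frac14$.
\end{proof}

\subsection{The optimal gap}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Suppose first that $\mfr{n}$ is not abelian. The case $n=3$ is Proposition \ref{prop:heisenberg}. If $n=4$, there are two algebras, with $D_{\mfr{n}} = \frac13\diag(1,2,3,4)$ and $D_{\mfr{n}} = \frac13\diag(2,2,3,4)$; see \cite{Wi}. Both have $\tau \geq \frac{10}{3}$. If $n \geq 5$, the same bound on $\tau$ follows from Corollary \ref{cor:tau}. By part (b) and \eqref{eq:sigma-tau},
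\[ \gamma \geq \tfrac56 - \tfrac{9}{16} = \tfrac{13}{48} > \tfrac14. \]

Now let $\mfr{n}$ be abelian. Proposition \ref{prop:abelian} gives $\gamma>\frac14$ unless $n=1$, or $n=2$ and the metric is Einstein. This leaves $\R$, $\RH^2$, $\RH^3$, and $\RH^2 \times \RH^2$. The line has $\gamma \geq \half$ by \eqref{eq:form}, and $\RH^3$ is covered by Lemma \ref{lem:symmetric}. By part (c), $\RH^2$ has $\gamma = 0$ and $\RH^2 \times \RH^2$ has $\gamma = \frac14$.
\end{proof}

\section{Dynamical stability}\label{sec:dynamical}

We finish by proving Theorem \ref{thm:dynamical}. As in \cite{SSS}, we combine an $L^2$ energy estimate with interior parabolic estimates. The extra difficulty is that $X$ is unbounded in the non-Einstein case. We avoid it by undoing the normalization on each unit time interval.

\begin{proof}[Proof of Theorem \ref{thm:dynamical}]
In DeTurck gauge, the flow for $\hat g = g + h$ is
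\[ \partial_t \hat g = -2\Rc(\hat g) - 2\hat g + \mcl{L}_{X+V}\,\hat g, \qquad V := \tr_{\hat g}(\nabla^{\hat g} - \nabla^g). \]
This equation is autonomous, and we first study it for $0 \leq t \leq 1$. Let $\psi_t$ be the flow of $X$, define $s$ by $1+2s = e^{2t}$, and put
\[ \bar g(s) := e^{2t}\psi_{-t}^*g, \qquad k(s) := e^{2t}\psi_{-t}^*h(t), \qquad \tilde g := \bar g + k. \]
Then $\bar g$ is a Ricci flow of left-invariant metrics, and the equation says that $\tilde g$ solves the Ricci--DeTurck flow with background $\bar g$. By \cite[Lemma 2.1]{Sh}, this means
\begin{equation}\label{eq:deturck}
\partial_s k = \tilde g^{ab}\nabla_a\nabla_b k + 2\Ro k - \Ric \circ k - k \circ \Ric + \nabla k * \nabla k + \Rm * k * k.
\end{equation}
Here the connection and curvature are those of $\bar g(s)$, and $*$ denotes contractions whose coefficients depend smoothly on $k$.

On our compact time interval, the metrics $\bar g(s)$ have uniformly bounded geometry. So Schauder theory and the contraction mapping principle provide $\delta_0,C_0>0$ such that, if $\|h(0)\|_{C^{2,\rho}} \leq \delta_0$, then \eqref{eq:deturck} has a solution on the whole interval, with
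\begin{equation}\label{eq:schauder}
\sup_{0 \leq t \leq 1}\|h(t)\|_{C^{2,\rho}} \leq C_0\|h(0)\|_{C^{2,\rho}}, \qquad
\|h(1)\|_{C^{2,\rho}} \leq C_0\sup_{0 \leq t \leq 1}\|h(t)\|.
\end{equation}
The second bound is the interior estimate for \eqref{eq:deturck}, regarded as a homogeneous linear system for $k$ with H\"older continuous coefficients.

Next suppose that $h(0) \in L^2$. Let $d$ be the distance from the identity, and let $\phi_R := \min\{1,e^{\kappa(R-d)}\}$, where $\kappa$ is fixed so large that $e^{-\kappa d}$ is integrable. Then $|d\phi_R| \leq C\phi_R$. For small $\delta_0$, pairing \eqref{eq:deturck} with $\phi_Rk$ gives
\[ \frac{d}{ds}\int \phi_R|k|^2 + \int \phi_R|\nabla k|^2 \leq C\int \phi_R|k|^2, \]
with $C$ independent of $R$. By Gronwall's inequality, $k$ is bounded in $L^2$, and $\nabla k$ is square integrable in space and time. The terms containing $d\phi_R$ therefore tend to zero as $R \to \infty$, and we may drop the weight.

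We have $\|h(t)\|^2 = (1+2s)^{-N/2}\int |k|^2\,d\mathrm{vol}_{\bar g}$. When we differentiate this, the variation of $\bar g$ cancels the Ricci terms of \eqref{eq:deturck}. The volume form and the power of $1+2s$ together contribute $-(\scal + N) = -\tr D$ in the time $t$. Thus, for almost every $t$,
\[ \frac12\frac{d}{dt}\|h\|^2 \leq -G(h) + C\delta_0\big(\|\nabla h\|^2 + \|h\|^2\big), \qquad G(h) := q(h) + \half(\tr D)\|h\|^2. \]
By density, $G(h) \geq \gamma\|h\|^2$ on $W^{1,2}$, and $\gamma>0$ by Theorem \ref{thm:main}. Since the curvature is bounded, it follows that $\|\nabla h\|^2 + \|h\|^2 \leq CG(h)$. After decreasing $\delta_0$, we obtain
\begin{equation}\label{eq:decay}
\|h(t)\| \leq e^{-\gamma't}\|h(0)\| \qquad (0 \leq t \leq 1).
\end{equation}

Finally, let $\delta := \delta_0/(1+C_0)$ and $\|h_0\|_* \leq \delta$. Applying \eqref{eq:schauder} and \eqref{eq:decay} inductively, we find for every integer $m \geq 0$ that
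\[ \|h(m)\| \leq e^{-\gamma'm}\|h_0\|, \qquad \|h(m+1)\|_{C^{2,\rho}} \leq C_0e^{-\gamma'm}\|h_0\| \leq \delta_0. \]
So the solution exists for all time. The same two estimates give the asserted decay between integer times.
\end{proof}

\end{document}
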